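\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\sep}{sep}
\newcommand\Z{\mathbb Z}

\begin{document}

\title{Chronological tests, a shared clock and the separating words problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any two distinct words of length at most $n$ are separated by a
deterministic finite automaton with $n^{O(1/\log\log n)}$ states. The best
previous bound we know of, due to Chase, is $n^{1/3}$ up to logarithmic factors.
The automaton finds its way through a word by chronological tests, that is,
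Boolean iterated sums of smaller tests. These are nested over many scales, and
all scales share one counter modulo a prime. It follows that the full
transformation monoids satisfy no identities of polynomial length.
\end{abstract}

\tableofcontents

\section{Introduction}

A deterministic finite automaton \emph{separates} two words if it accepts
exactly one of them. Let $\sep(n)$ be the least number of states that suffices
to separate any two distinct words of length at most $n$. The \emph{separating
words problem}, posed by Goral\v{c}\'ik and Koubek \cite{GK}, asks how fast this
function grows. They proved $\sep(n)=o(n)$. Robson \cite{Rob} obtained
$O(n^{2/5}\log^{3/5}n)$, and Chase \cite{Cha} obtained $O(n^{1/3}\log^7n)$. The
known lower bounds are of order $\log n$ \cite{DESW}.

\begin{example}\label{ex:robson}
The following construction is Robson's starting point. Let $u,v$ have length $n$,
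and let $w$ be the factor of $u$ of length $\ell$ that ends at their first
difference. If $w$ has no period $\le\ell/2$, it occurs $O(n/\ell)$ times in
$u$ and $v$. Hence there is a prime $Q$, of size $n/\ell$ up to logarithmic
factors, such that no other occurrence is congruent to this one modulo $Q$.
The automaton counts modulo $Q$ and looks for $w$ at the right residue only.
Reading $w$ costs $\ell$ states, so one gets about $\sqrt n$.
\end{example}

To do much better, one has to recognize factors that are far longer than the
number of states.
\begin{quote}
\emph{Our goal is to show that this can be done, and that the growth of
$\sep(n)$ is not polynomial.}
\end{quote}

\begin{theorem}\label{thm:main}
There is a constant $c$ such that $\sep(n)\le n^{c/\log\log n}$ for all
sufficiently large $n$, over every alphabet. In particular
$\sep(n)=O(n^\varepsilon)$ for every $\varepsilon>0$.
\end{theorem}

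\begin{corollary}\label{cor:id}
Every nontrivial identity of the monoid of all self-maps of a $k$-element set
has length $k^{\Omega(\log\log k)}$.
\end{corollary}

The theorem does not determine the order of $\sep(n)$, which may well be
$\log n$. Its proof has two main ingredients.

\begin{enumerate}
\item \textbf{Chronological tests.}
Diehl, Ebrahimi-Fard and Tapia \cite{DET} treat questions of the form ``does
this happen, and afterwards that?'' as iterated sums over a semiring. Chen's
identity evaluates such a sum in one pass, at a cost linear in its depth. Our tests
resemble such sums over the Boolean semiring, with small automata as the individual
events. A chain of $m$ tests costs only the \emph{sum} of their sizes, while the
probability that all of them are deceived decays exponentially in $m$.

\item \textbf{One clock for all scales.}
In place of a whole factor, we test a few of its letters. Moving to those letters
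is a smaller instance of the same task. The instances are chosen before the
prime $Q$, and there are few of them. One counter modulo $Q$ therefore serves
them all, and we pay for it once.
\end{enumerate}

A few letters need not identify a factor. We choose them so that a different
factor with the same letters has lower \emph{rank}. Whenever a test passes at too
many places, some of those places yield a test of lower rank. There are few
ranks, so this process soon stops. Long repetitions are treated by testing for
the place where they end.

Section~\ref{sec:machines} introduces the machines and states the proposition
that is proved by induction over the scales. Section~\ref{sec:probes} contains
the combinatorics of ranks. Section~\ref{sec:beacons} turns it into machines, and
Section~\ref{sec:step} completes the induction. Open questions are collected in
Section~\ref{sec:concl}.

\medskip
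\noindent\textbf{Related works}

Combining an aperiodic factor with a residue class is due to Robson \cite{Rob}.
Chase \cite{Cha} combines it with estimates for sparse polynomials, which we do
not need. Replacing a pattern by logarithmically many of its letters, chosen by
halving, is Vishkin's deterministic sampling \cite{Vis}; the same halving
argument is standard for witness sets \cite{KLRS}. Our Lemma~\ref{lem:teach} is a
variant of it. Treating periodic and aperiodic contexts separately is familiar
from string synchronizing sets \cite{KK}, and comparing integers modulo a random
prime is classical fingerprinting. The connection between separation and
identities is studied in \cite{BKSS} and, for weighted automata, in \cite{IM}.

Besides Chebyshev's estimates for
primes, we use only the theorem of Fine and Wilf \cite{FW}: a word of length at
least $p+p'$ with periods $p$ and $p'$ has period $\gcd(p,p')$.

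\section{Chronological products of automata with a clock}\label{sec:machines}

A \textbf{text} is a sequence $x\in\{0,1\}^\Z$. We write
$x[s,e)=x_s\cdots x_{e-1}$. \emph{Time} $t$ is the moment just before $x_t$ is
read. All intervals are intervals of integers.

\begin{definition}
Let $Q$ be a prime. A \textbf{machine} has a finite set of states, one of them
initial. Its transition at time $t$ depends on the state, on $x_t$ and on
$t\bmod Q$. Some transitions are marked, and taking a marked transition on $x_t$
is a \textbf{signal} at time $t+1$. The \textbf{size} of the machine is its number
of states. It is \emph{started at $s$} if it is in the initial state at time $s$.
\end{definition}

A machine of size $\sigma$ is simulated by an ordinary automaton with $Q\sigma$
states. Its behaviour does not change if the text and the starting time are
translated by a multiple of $Q$. There is a one-state machine, the
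\emph{clock}, that signals exactly in a prescribed residue class. Running
machines side by side multiplies their sizes, also when one of them restarts
another. Running them one after another is cheaper.

Put $\kappa_A(s,e)=1$ if the machine $A$, started at $s$, first signals at $e$,
and $\kappa_A(s,e)=0$ otherwise.

\begin{lemma}[Chronological product]\label{lem:chen}
For machines $A_1,\dots,A_m$ there is a machine $A$, whose size is the sum of
their sizes, such that on every text
\[
 \kappa_A(s,e)=\bigvee_{s=c_0<c_1<\dots<c_m=e}\ \bigwedge_{i=1}^m
 \kappa_{A_i}(c_{i-1},c_i).
\]
\end{lemma}

\begin{proof}
Split the iterated sum at $c_1$, as in Chen's identity. At most one value of
$c_1$ contributes, namely the first signal of $A_1$. The same holds for $c_2$,
and so on. So take the disjoint union of the state sets, redirect the marked
transitions of $A_i$ to the initial state of $A_{i+1}$, and keep only the marks
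of $A_m$.
\end{proof}

\textbf{From now on $n$ is sufficiently large.} With natural logarithms, set
\begin{gather*}
 J=\lfloor\tfrac18\log\log n\rfloor,\qquad T=\lceil n^{1/J}\rceil,\qquad
 \Lambda=n^3,\qquad L=\lceil\log_2(\Lambda+1)\rceil,\\
 D=(J+1)(2L+1),\quad m=2DL,\quad R=2(L+2)^{J+1}+1,\quad M=(R+1)m+1,\\
 K=T^4,\qquad E=T^6,\qquad F=T^{16},\qquad \ell_i=2T^i .
\end{gather*}
Then $\log M=O((\log\log n)^2)$, so $M^J=T^{o(1)}$. The prime $Q$ always lies in
$(T^{17},T^{18}]$.

A \emph{fingerprint prime} $q$ is chosen uniformly among the first $400L$ primes.
It satisfies $q\le L^2<M$, and it divides a given nonzero integer of absolute
value at most $\Lambda$ with probability at most $1/400$.

\begin{definition}
The \textbf{context} of a time $t$ at level $i$ is $y_i(t)=x[t-\ell_i,t)$. If
$y_i(t)=y$, we call $t$ a \textbf{copy} of $y$. For $i\ge1$, a word of length
$\ell_i$ is \textbf{repetitive} if it has a period $\le T^{i-1}$. Put
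\[
 S_h=\{t: \text{none of } y_1(t),\dots,y_h(t)\text{ is repetitive}\},
 \qquad S_0=\Z .
\]
An interval $[s,e]$ is \textbf{$k$-short} if $e-s\le\Lambda$ and
$S_k\cap(s+K\ell_k,e)=\emptyset$. It is \textbf{admissible} if $x[s,e)$ does not
end in $w^E$ for any nonempty word $w$.
\end{definition}

Membership of $t$ in $S_h$ depends only on $y_h(t)$. Subintervals of $k$-short
intervals are $k$-short. If $[s,e]$ is admissible, so is $[s',e]$ for
$s\le s'\le e$.

\begin{example}
A small machine cannot stop deep inside a long block of zeros, which is why we
need admissibility. It can, however, wait for the end of the block. Accordingly,
a $1$-short interval may end with a very long block of zeros, since the times
deep inside the block are not in $S_1$.
\end{example}

\begin{lemma}\label{lem:sites}
\begin{enumerate}[label=(\alph*)]
\item If $t\in S_h$, then the least period of $y_h(t)$ exceeds $T^{h-1}$, and
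distinct copies of $y_h(t)$ are more than $T^{h-1}$ apart.
\item A repetitive word of length $\ell_{h+1}$ has the same least period as its
suffix of length $\ell_h$. Hence it is determined by that suffix.
\item If $e\in S_h$ and $[s,e]$ is not admissible, there is $d>T^{h-1}$ such that
the times $e-id$, $0\le i\le E/2$, are copies of $y_h(e)$ in $[s,e]$.
\item If $b<c$, $c\in S_k$ and $S_{k+1}\cap(b,c]=\emptyset$, then
$x[b-\ell_k,c)$ has a period $\le T^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) is immediate, as two copies at distance $d<\ell_h$ give the period $d$.

(b) Let $d\le T^h$ be a period of the word, and let $p\le d$ be the least period
of the suffix. By Fine--Wilf, $p$ divides $d$. So the whole word has period $p$.

(c) Let $x[s,e)$ end in $w^E$ with $|w|=d$. Let $i\ge1$ be least with
$d\le T^{i-1}$. Then $\ell_i\le2T^2d\le Ed$, so $y_i(e)$ is repetitive and $i>h$.
Thus $d>T^{h-1}$ and $\ell_h<2Td$. Since $E/2+2T\le E$, the contexts in question
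lie inside $w^E$.

(d) Let $p$ be the least period of $y_k(c)$. If $t\in(b,c]$ is a copy of
$y_k(c)$, then $y_{k+1}(t)$ is repetitive. By (b) it has period $p\le T^k$, so
$t-p$ is again a copy. Apply this to $t=c,c-p,\dots$ as long as $t>b$.
Consecutive words $y_{k+1}(t)$ overlap in at least $p$ letters, and together they
cover $x[b-\ell_k,c)$.
\end{proof}

In particular, for $h\le k$,
\begin{equation}\label{eq:tiny}
 \text{an interval of length $\le T^{h+1}$ that ends in $S_h$ is $k$-short and
 admissible.}
\end{equation}

Define $\sigma_0=3$, $C_0=0$, and
\[
 \sigma_{k+1}=(M\sigma_k)^{24},\qquad C_{k+1}=2M^2(C_k+F).
\]

\begin{proposition}\label{prop:main}
The following statements hold for $0\le k\le J$ and every text $x$. In each of
them the machines have size at most $\sigma_k$. They exist for all primes
$Q\in(T^{17},T^{18}]$ apart from at most $C_k$ exceptions, which may depend on
$x$ and on the given times.
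\begin{description}
\item[$(N_k)$ Navigation.] Let $s<e$, and let $[s,e]$ be $k$-short and admissible.
There is a machine that, started at $s$ on $x$, first signals at $e$.
\item[$(A_k)$ Letter test.] Let $[s,j]$ be $k$-short. There is a random machine
with the following property. For every $e\in(j,s+\Lambda]$ and every text $x'$
with $x'_j\ne x_j$, the runs started at $s$ on $x$ and on $x'$ are in different
states at time $e$ with probability at least $3/4$.
\item[$(B_k)$ Reset.] Let $e_0<\dots<e_M$, where $[e_0,e_M]$ is $k$-short and all
$[e_0,e_g]$ are admissible. There are $g\in[1,M-m]$ and $f\in(e_0,e_g]$,
independent of $Q$, and a machine that, from \emph{any} state at time $e_0$,
signals on $x$ at time $f$ and at no time in $(f,e_{g+m}]$.
\end{description}
\end{proposition}

A random machine is a probability distribution on deterministic machines.

\begin{proof}[Proof of Theorem~\ref{thm:main} from Proposition~\ref{prop:main}]
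Words of different lengths are separated by counting modulo a prime of size
$O(\log n)$. So let $u,v$ have the same length $e\le n$, and let $u_j\ne v_j$,
with positions numbered from $0$. Map the letter $u_j$ to $1$ and all other
letters to $0$, and extend both words to texts. The interval $[0,j]$ is
$J$-short, because $T^J\ge n$.

The recursions give $C_J\le(4M^2)^JF\le T^{17}$ and
$\log\sigma_J\le3\cdot24^J\log M\le\log T$; here we use $24^J\le(\log n)^{0.4}$.
There are more than $T^{17}$ primes in $(T^{17},T^{18}]$, so one of them is not
exceptional for $(A_J)$. Some machine in the support of the letter test then ends
in different states on the two words. It gives an automaton with at most
$Q\sigma_J\le T^{19}=n^{O(1/\log\log n)}$ states that separates $u$ and $v$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:id}]
No automaton with $k$ states separates the two sides of such an identity. If they
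have length at most $n$, then $k<\sep(n)\le n+2$. Theorem~\ref{thm:main} now
gives $c\log n\ge\log k\cdot\log\log(k-1)$ for large $k$.
\end{proof}

A $0$-short interval has length at most $2K+1<Q$. So the clock proves $(N_0)$,
and also $(B_0)$ with $g=1$ and $f=e_1$. For $(A_0)$, wait for the residue of $j$
and store the letter found there. It remains to pass from $k$ to $k+1\le J$.

\section{Samples and probes over a short interval}\label{sec:probes}

This section involves neither machines nor $Q$. Fix $k<J$, a text $x$ and a
$(k+1)$-short interval $W$, the \textbf{ambient interval}.

\begin{lemma}\label{lem:teach}
Let $\mathcal Y$ be a set of at most $\Lambda+1$ binary words of equal length.
One can assign to each $y\in\mathcal Y$ a number $r(y)\in\{0,\dots,L\}$ and a set
$\tau(y)$ of at most $2L$ positions, such that every other word
$y'\in\mathcal Y$ that agrees with $y$ on $\tau(y)$ has $r(y')<r(y)$.
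\end{lemma}

\begin{proof}
Let $N(y,\tau)$ count the words of $\mathcal Y$ that agree with $y$ on $\tau$. Put
\[
 v(y)=\min_\tau\ (3/2)^{|\tau|}N(y,\tau)\in[1,\Lambda+1],\qquad
 r(y)=\lfloor\log_2v(y)\rfloor,
\]
and let $\tau=\tau(y)$ attain the minimum. Then $(3/2)^{|\tau|}\le\Lambda+1$, so
$|\tau|\le2L$. Suppose that $y'$ agrees with $y$ on $\tau$ and differs from it at
$j$. By minimality $N(y,\tau\cup\{j\})\ge\frac23N(y,\tau)$. Hence
$N(y',\tau\cup\{j\})\le\frac13N(y,\tau)$, and $v(y')\le v(y)/2$.
\end{proof}

Apply the lemma to $\{y_i(t):t\in W\}$ for each $i\le k+1$.

\begin{definition}
A \textbf{family} of level $h\le k+1$ consists of all $t\in S_h\cap W$ with a
prescribed value of $r(y_h(t))$ and, if $h\ge1$, a prescribed context
$y_{h-1}(t)$. Its \textbf{rank} is the sequence
\[
 \rho_h(t)=\bigl(r(y_0(t)),\dots,r(y_h(t))\bigr),
\]
which is the same for all members. One sequence is \textbf{lower} than another if
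it properly extends it, or if it is smaller at the first entry where they differ.
This is the Kleene--Brouwer order, and it is total.
\end{definition}

Within $W$, membership in a family of level $h$ depends only on $y_h(t)$. By
Lemma~\ref{lem:sites}(a), members are more than $T^{h-2}$ apart.

The \textbf{sample} of $t\in S_h\cap W$ is a set of at most $D$ offsets in
$[1,\ell_h]$, counted backwards from $t$. It consists of the offset $1$ and, for
each $i\le h$, the positions $\tau(y_i(t))$. In addition, for $1\le i\le h$, there
is at most one repetitive word of length $\ell_i$ ending in $y_{i-1}(t)$. If it
exists, we include one position at which it differs from $y_i(t)$. We make these
choices so that they depend only on $y_h(t)$. A time $t'$ \textbf{matches} $t$ if
$x_{t'-o}=x_{t-o}$ for all offsets $o$ in the sample.

\begin{lemma}\label{lem:match}
Let $t\in S_h\cap W$, and let $t'\in W$ match $t$. Then $t'$ is a copy of
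$y_h(t)$, or it lies in one of at most $T$ families of rank lower than
$\rho_h(t)$. These families can be chosen to depend only on the family of $t$.
\end{lemma}

\begin{proof}
Let $i\le h$ be least with $y_i(t')\ne y_i(t)$. Then $r(y_i(t'))<r(y_i(t))$ by
Lemma~\ref{lem:teach}. If $i\ge1$, the additional position shows that $y_i(t')$ is
not repetitive. So $t'\in S_i$, and $t'$ lies in a family of level $i$ and lower
rank. That family is determined by $i$, by $r(y_i(t'))$ and by $y_{i-1}(t)$. This
leaves at most $(J+1)(L+1)\le T$ possibilities.
\end{proof}

\begin{definition}
A \textbf{ladder} of level $h\le k$ is a sequence $e_0<\dots<e_M$ in $S_h\cap W$
with gaps at least $\ell_h$, such that $[e_0,e_M]$ is $k$-short and all
$[e_0,e_g]$ are admissible.
\end{definition}

\begin{lemma}\label{lem:ladder}
If a family $Z$ has at least $T^7$ members in an interval $I\subseteq W$, then its
level $h$ is at most $k$, and $Z\cap I$ contains a ladder of level $h$.
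\end{lemma}

\begin{proof}
Write $W=[s,e]$ and $s_1=s+K\ell_{k+1}$. A family of level $k+1$ lies in
$[s,s_1]\cup\{e\}$, so it has at most $2KT^2+2<T^7$ members. Hence $h\le k$.

Call $2T^2M+1\le T^3$ consecutive members of $Z\cap I$ a \emph{block}. We claim
that some block spans a $k$-short interval. Let $c$ be the last time of
$S_k\cap(s_1,e)$, or $c=s_1$ if there is none. One of the intervals $[s,s_1]$,
$(s_1,c]$, $(c,e]$ contains at least $T^7/3$ members of $Z\cap I$.
\begin{itemize}
\item If it is the first, it contains $T$ disjoint blocks. One of them spans at
most $K\ell_{k+1}/T=K\ell_k$.
\item If it is the second, $x[s_1-\ell_k,c)$ has a period $\le T^k$ by
Lemma~\ref{lem:sites}(d). Consecutive members there are at most $T^k$ apart, so a
block spans at most $T^{k+3}\le K\ell_k$.
\item If it is the third, no time of $S_k$ lies strictly inside the span of a
block there.
\end{itemize}
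Take every $2T^2$-th member of such a block, starting with the first. The gaps
are at least $2T^2\cdot T^{h-2}=\ell_h$. If some $[e_0,e_g]$ were not admissible,
Lemma~\ref{lem:sites}(c) would put more than $E/2>T^3$ members in the block.
\end{proof}

Repetitions give a second kind of ladder. Let $z\in S_h$ with $h\le k$, and let
$y=y_h(z)$ have least period $p\le T^h$. Let $p'\le3T^h$ be the least multiple of
$p$ with $p'\ge\ell_h$, and put $e_g=z-(M-g)p'$. Suppose that these times lie in
$W$ and that $x[e_0-\ell_h,z)$ has period $p$. Then they are copies of $y$, and
\begin{equation}\label{eq:span}
 z+p-e_0\le(3M+1)T^h\le T^{h+1}\le T^2p .
\end{equation}
By \eqref{eq:tiny} they form a ladder, the \textbf{run ladder} ending at $z$.

\begin{definition}
There are three kinds of \textbf{probes}. Each has a set of \textbf{echoes}
in $W$.
\begin{itemize}
\item The \emph{empty probe} has all times as echoes.
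\item A \emph{plain probe} is a ladder of level $h$ contained in one family. Its
echoes are the times that match some time of the ladder.
\item A \emph{run probe} is a word $y=y_h(z)$, where $z\in S_h\cap W$ and $h\le k$,
with least period $p\le T^h$. A time $t$ is \textbf{regular} if it is a copy of
$y$ and $x[t-\ell_h,t+\ell_{h+1})$ has period $p$. The echoes are the times that
match $z$ and are not regular.
\end{itemize}
Nonempty probes are ranked by the sequence $\rho_h$ of their times. For equal
sequences, a run probe is lower than a plain probe. The empty probe is highest.
There are at most $R$ ranks.
\end{definition}

\begin{lemma}[Descent]\label{lem:descent}
Suppose that an interval $I\subseteq W$ contains more than $F$ echoes of a probe
$\beta$. Then there is a probe of lower rank that is either
\begin{enumerate}[label=(\roman*)]
\item a plain probe contained in $I$, or
\item a run probe $y$, of level $h$ and least period $p$, with copies
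$z_1,z_2\in I$ such that $z_2-z_1$ is a multiple of $p$, $z_2-z_1\ge Ep$, and
$x[z_1-\ell_h,z_2)$ has period $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\beta$ is empty, one of the at most $L+1$ families of level $0$ has $T^7$
members in $I$, and Lemma~\ref{lem:ladder} gives (i). So let $\beta$ have level
$h$ and sequence $\rho_h$. By the same lemma, we may assume that every family of
rank lower than $\rho_h$ has fewer than $T^7$ members in $I$.

The probe involves at most $M+1$ contexts of level $h$. By
Lemma~\ref{lem:match}, fewer than $T^8$ echoes in $I$ are not copies of one of
them. So one such context $y$ has at least $T^{15}$ copies in $I$ that are echoes.
Let $p$ be its least period.

Call a copy $t$ of $y$ \emph{initial} if $y_{h+1}(t)$ is not repetitive. The
initial copies in $W$ lie in at most $L+1$ families of level $h+1$, whose ranks
extend $\rho_h$. Hence $I$ contains at most $(L+1)T^7$ of them. In particular
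some copy is not initial, so $p\le T^h$ by Lemma~\ref{lem:sites}(b).

If a copy $t$ is not initial, then $y_{h+1}(t)$ has period $p$, and $t-p$ is a
copy. Link $t$ to $t-p$ when both lie in $I$. This partitions the copies in $I$
into progressions of difference $p$, which we call \emph{trains}. If a train runs
from $z_1$ to $z_2$, then $x[z_1-\ell_h,z_2)$ has period $p$. Its first term is
initial or lies among the first $p$ times of $I$, and those times contain at most
one copy. So there are at most $T^8$ trains.

Suppose that $\beta$ is a run probe. A copy that is not regular lies less than
$\ell_{h+1}$ before the end of its train. As $p>T^{h-1}$, each train contains at
most $2T^2+1$ echoes. This contradicts $T^8(2T^2+1)<T^{15}$.

So $\beta$ is plain. Some train has at least $T^7>E$ terms, and the run probe $y$
satisfies (ii).
\end{proof}

\section{Beacons}\label{sec:beacons}

We now assume $(N_k)$, $(A_k)$ and $(B_k)$ for all texts, and keep the ambient
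interval $W$. Our aim is a machine that signals at a known time and can be misled
only by echoes.

\begin{lemma}[Verifier]\label{lem:ver}
Let $[s,e]$ be $k$-short and admissible, and let $s\le j<e$. There is a random
machine $V$ of size at most $M\sigma_k^2$ with the following properties when it is
started at $s$.
\begin{enumerate}[label=(\alph*)]
\item It signals at most once, and only at a time congruent to $e$ modulo $Q$.
On $x$ it signals at $e$.
\item On any text, it signals in $(s,s+\Lambda]\setminus\{e\}$ with probability at
most $1/4$.
\item On any text $x'$ with $x'_j\ne x_j$, it signals in $(s,s+\Lambda]$ with
probability at most $1/4$.
\end{enumerate}
It uses one instance of $(N_k)$, independent of $j$, and one instance of $(A_k)$.
\end{lemma}

\begin{proof}
Run side by side the navigator for $[s,e]$, the letter test for $[s,j]$, and a
counter of the elapsed time modulo an independent fingerprint prime. At the first
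signal of the navigator, signal if the residue modulo $Q$, the counter and the
state of the letter test are all as they are on $x$ at time $e$. In either case
enter a dead state.

The navigator is deterministic. If its first signal is not at $e$, the counter
detects this with probability at least $399/400$. If it is at $e$ and
$x'_j\ne x_j$, the letter test detects this with probability at least $3/4$.
\end{proof}

Let $e_0<\dots<e_M$ be a ladder of level $h$. Apply $(B_k)$ to it, and put
\[
 t_0=f,\qquad t_i=e_{g+i}\quad(1\le i\le m).
\]
These times do not depend on $Q$. Each $[t_{i-1},t_i]$ is $k$-short, admissible
and of length at least $\ell_h$. Choose an offset $o_i$ uniformly from the sample
of $t_i$, and let $V_i$ be the verifier for $[t_{i-1},t_i]$ and the position
$t_i-o_i$. All random choices are independent.

An \textbf{attempt} is a run of the chronological product of $V_1,\dots,V_m$. It
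\emph{succeeds} when $V_m$ signals, and it then ends. The \textbf{scanner} runs the
machine of $(B_k)$ all the time. Whenever that machine signals at a time congruent
to $t_0$ modulo $Q$, the scanner begins a new attempt and discards the current
one. Initially no attempt is running. The scanner signals when an attempt
succeeds.

Its size is at most $M^2\sigma_k^3$. Counting all possible offsets, it uses at most
$m(D+1)+1$ instances of the statements at level $k$.

\begin{lemma}[Scanner]\label{lem:scan}
The random choices can be fixed so that the following hold on $x$.
\begin{enumerate}[label=(\alph*)]
\item From any state at time $e_0$, the scanner begins an attempt at $t_0$. This
attempt is not interrupted and succeeds at $t_m$.
\item Every attempt that begins and succeeds in $W$ has a \textbf{witness}: for
some $i$, its $i$-th verifier signals at a time $t$ that matches $t_i$ and
satisfies $t\equiv t_i\pmod Q$.
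\item For a run ladder, if this witness is regular, the attempt succeeds at
$t+t_m-t_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) holds for all choices, by $(B_k)$ and Lemma~\ref{lem:ver}(a).

For (b), fix a starting time in $W$ congruent to $t_0$. The verifier $V_i$ is
always started at a time congruent to $t_{i-1}$, so Lemma~\ref{lem:ver} applies to
a translate of $x$. Call step $i$ \emph{bad} if $V_i$ signals at a time in $W$ that
does not match $t_i$. Condition on the earlier steps, let $V_i$ start at $c$, and
put $c^*=c+t_i-t_{i-1}$.

If $c^*$ matches $t_i$, the step is bad with probability at most $1/4$, by
Lemma~\ref{lem:ver}(b). Otherwise $o_i$ is an offset of disagreement with
probability at least $1/D$, and then Lemma~\ref{lem:ver}(c) applies. In both cases
the step is bad with probability at most $1-1/(2D)$. So all $m$ steps are bad with
probability at most
\[
 \Bigl(1-\frac1{2D}\Bigr)^m\le\exp(-L)<\frac1{\Lambda+1}.
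\]
A union bound over the starting times proves (b).

In (c), the remaining verifiers read the same letters at the same residues as in
(a), because $t_m-t_i\le\ell_{h+1}$ by \eqref{eq:span}.
\end{proof}

\begin{lemma}[Beacon]\label{lem:beacon}
Let $I\subseteq W$ be an interval with more than $F$ echoes of a probe $\beta$. Let
$e'\in W$ be such that $e'\ge\max I$ and $[\min I,e']$ is admissible. Then there are
a probe $\beta'$ of lower rank and a $k$-short admissible \textbf{window}
$[a,b]\subseteq[\min I,e']$ with $a<b$, both independent of $Q$, with the following
property.

Let $I'$ be an interval with $[a,b]\subseteq I'\subseteq W$ that contains at most
$F+1$ echoes of $\beta'$. For all but $M(C_k+F)$ primes $Q$ there is a machine of
size at most $M^5\sigma_k^7$ such that, on $x$,
\begin{enumerate}[label=(\roman*)]
\item if started at $\min I'$, it first signals at $b$;
\item from any state at time $a$, it signals at $b$ and at no later time in $I'$.
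\end{enumerate}
\end{lemma}

\begin{proof}
Take $\beta'$ from Lemma~\ref{lem:descent}. In each case we use the scanner of a
ladder, with times $t_0,\dots,t_m$. We exclude all primes that divide a nonzero
difference $t-t_i$, where $t\in I'$ is an echo of $\beta'$ and $1\le i\le m$. There
are at most $(F+1)mL\le MF$ of them.

Call an attempt \emph{foreign} if it begins and succeeds in $I'$, and it either
succeeds by time $t_0$ or begins after $t_m$. Its witness $t$ differs from $t_i$
and is congruent to it. Consequently,
\begin{equation}\label{eq:foreign}
 \text{the witness of a foreign attempt is not an echo of $\beta'$.}
\end{equation}

\emph{Plain probe.} Take the scanner of $\beta'$ and the window $[e_0,t_m]$. Every
witness is an echo, so there are no foreign attempts. Both claims follow from
Lemma~\ref{lem:scan}(a).

\emph{Run probe.} Let $y,h,p,z_1,z_2$ be as in Lemma~\ref{lem:descent}(ii). Let $j$
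be the least index $\ge z_2$ with $x_j\ne x_{j-p}$. It exists and is less than $e'$,
since otherwise $x[z_1,e')$ would end in an $E$-th power. Let $z\le j$ be the last
time congruent to $z_1$ modulo $p$, and take the run ladder ending at $z$. By
\eqref{eq:span} we have $e_0\ge z_1$ and $j-e_0\le T^{h+1}$.

Let $a=e_0$. Let $b$ be the first time after $j$ that lies in $S_h\cup\{e'\}$. Then
$[a,b]$ is $k$-short, since $S_k\cap(a,b)\subseteq(a,j]$. It is admissible if
$b=e'$. If $b\in S_h$ and it were not admissible, Lemma~\ref{lem:sites}(c) would give
$E/2$ times of $S_h$ in $[a,j]$ with gaps greater than $T^{h-1}$. This contradicts
$j-a\le T^{h+1}$.

Let $\tilde x$ be the text of period $p$ that extends $x[z_1-\ell_h,j)$. Then
$\tilde x_j\ne x_j$. We use two more verifiers, both for the position $j$:
\[
 V_{\rm exit}\ \text{ for $[t_m,b]$ in the text $x$},\qquad
 V_{\rm run}\ \text{ for $[t_m,z+p]$ in the text $\tilde x$}.
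\]
The second exists by \eqref{eq:tiny} and \eqref{eq:span}. By
Lemma~\ref{lem:ver}(c) we can fix them so that, started at $t_m$, the verifier
$V_{\rm exit}$ is silent on $\tilde x$ up to time $z+p$, and $V_{\rm run}$ is silent
on $x$ up to time $b$.

The machine runs the scanner together with this pair, which is initially switched
off. Every signal of the scanner restarts the pair. A signal of $V_{\rm run}$
switches the pair off. A signal of $V_{\rm exit}$ is a signal of the machine, and it
is passed on before any restart at the same time.

By \eqref{eq:foreign}, a foreign attempt has a regular witness $t$. By
Lemma~\ref{lem:scan}(c) and \eqref{eq:span}, the pair it starts reads
$\tilde x[t_m,z+p)$ at the intended residues. So that pair is switched off or
restarted before it can signal.

Moreover, no attempt begun after $t_m$ succeeds before $b$. Its witness would be a
regular time $t\in(t_m,b)$. Then $t\in S_h$, so $t\le j<t+\ell_{h+1}$, and
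regularity would give $x_j=x_{j-p}$.

Thus the pair started at $t_m$ is left alone and signals at $b$. Pairs started by
foreign attempts never signal. This proves (i) and (ii).

The size is at most $M^2\sigma_k^3(M^2\sigma_k^4+1)\le M^5\sigma_k^7$. We used at
most $m(D+1)+5\le M$ instances of the statements at level $k$.
\end{proof}

\section{From one scale to the next}\label{sec:step}

We prove the three statements at level $k+1$. All probes, windows and intervals
below are chosen without reference to $Q$.

\subsection{Reset}

Take $W=[e_0,e_M]$. If $e_{m+1}-e_0<F$, the clock works with $g=1$ and $f=e_1$.
Otherwise $[e_0,e_{m+1}]$ contains more than $F$ echoes of the empty probe.
Lemma~\ref{lem:beacon} then gives a probe with a window inside $[e_0,e_g]$, where
$g=m+1$.

Suppose that we have a probe with a window $[a,b]\subseteq[e_0,e_g]$. If
$[e_0,e_{g+m}]$ contains at most $F$ of its echoes, Lemma~\ref{lem:beacon}(ii) gives
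$(B_{k+1})$ with $f=b$. Otherwise apply the lemma to $I=[e_0,e_{g+m}]$ and
$e'=e_{g+m}$. The rank drops and $g$ increases by $m$. There are at most $R$ ranks
and $M=(R+1)m+1$, so the process stops with $g+m\le M$. Only the last machine is
used. Its size and its number of exceptions are within the required bounds.

\subsection{Navigation}

Take $W=[s,e]$. Let $\beta_0$ be the empty probe, $b_0=e$ and $u_0=\max(s,e-F)$. We
construct probes $\beta_i$, windows $[a_i,b_i]$ and times $u_i$ until $u_i=s$. As
long as $u_i>s$, the interval $[u_i,b_i]$ will contain $F+1$ echoes of $\beta_i$.

Given $u_{i-1}>s$, apply Lemma~\ref{lem:beacon} to $I=[u_{i-1},b_{i-1}]$ and $e'=e$.
If the resulting window $[a,b]$ contains more than $F$ echoes of its own probe,
apply the lemma again with $I=[a,b]$ and $e'=b$, and so on. Ranks decrease, so we
reach a probe $\beta_i$, lower than $\beta_{i-1}$, whose window
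$[a_i,b_i]\subseteq[u_{i-1},e]$ contains at most $F$ of its echoes. Let $u_i\ge s$ be
the largest time such that $[u_i,b_i]$ contains $F+1$ echoes of $\beta_i$. If there
is none, put $u_i=s$. The construction stops at some $i<R$.

From any given time $t\in[u_i,b_i)$, with $i\ge1$, one machine takes us to $b_i$. For
$t\le a_i$ this is Lemma~\ref{lem:beacon}(i) with $I'=[t,b_i]$. For $t>a_i$ it is
$(N_k)$, because the window is $k$-short and admissible. Since $b_i\ge u_{i-1}$, we
get from any given time in $[u_i,e]$ to a time in $[u_{i-1},e]$ with at most one
machine. From a time in $[u_0,e)$ the clock takes us to $e$, as $F<Q$.

Starting at $s$, we thus reach $e$ by a chronological product of at most $R$
machines. It has size at most $M^6\sigma_k^7$, and there are at most $M^2(C_k+F)$
exceptional primes. This proves $(N_{k+1})$.

\subsection{Letter test}

Let $[s,j]$ be $(k+1)$-short. We build a random machine of size at most
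$M^8\sigma_k^7$ that succeeds with probability at least $0.49$ for each $e$ and $x'$.
Three independent copies side by side then have size at most $\sigma_{k+1}$, and
they succeed with probability at least $1-0.51^3>3/4$.

The machine counts time modulo a fingerprint prime $q$, independent of its other
random choices. Let $b$ be the last time of $S_{k+1}\cap(s,j]$, or $b=s$ if there is
none. If $b>s$, then $[s,b]$ is admissible. Otherwise Lemma~\ref{lem:sites}(c) would
give $E/2$ times of $S_{k+1}$ in $[s,b)$ with gaps greater than $T^k$. They would all
lie in $[s,s+K\ell_{k+1}]$, which is too short.

If $b>s$, the machine first runs the navigator for $[s,b]$ and stores the time of
its signal modulo $q$. If on $x'$ this signal does not come at $b$, the states at time
$e$ differ with probability at least $399/400$. So we may assume that the next phase
begins at $b$ on both texts. If $[b,j]$ is $k$-short, that phase is the letter test
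of $(A_k)$, and we are done.

Otherwise let $c>b+K\ell_k$ be the last time of $S_k\cap(b,j)$. By
Lemma~\ref{lem:sites}(d), $x[b-\ell_k,c)$ extends to a text $\tilde x$ of least period
$p\le T^k$. Let $j_0\ge c$ be the first index after $b$ at which $x$ and $\tilde x$
differ, with $j_0=\infty$ if there is none. Put $j'=\min(j,j_0)$. We exclude the
primes that divide $p$, and put $P=pQ\le\Lambda$.

\medskip
\emph{Marks in the repetition.}
We work in the text $\tilde x$, with ambient interval $[b,b+\Lambda]$. It is
$(k+1)$-short, since $S_{k+1}$ is empty for $\tilde x$. Starting from the empty probe,
apply Lemma~\ref{lem:descent} to the whole ambient interval until a probe with at most
$F$ echoes is reached. The condition defining an echo is invariant under translation
by $p$, and $\Lambda\ge(F+1)p$. So no time at all satisfies it.

The probe is therefore a run probe $y$, of some level $h\le k$, and every copy of $y$
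is regular. If $p_y$ is the least period of $y$, each copy is followed by another at
distance $p_y$. Hence $\tilde x$ has period $p_y$, and so $p_y=p$. The copies of $y$
form one residue class modulo $p$.

Take the run ladder that ends at the last copy $z\le j'$. By \eqref{eq:span},
\[
 j'-e_0\le T^{h+1}\le\min(K\ell_k,\,T^2p),
\]
so $e_0>b$ and $j'-e_0<P$. Start its scanner at $b$, call the signals of the scanner
\emph{marks}, and put $a=t_m$.

On $\tilde x$ every witness is regular, so it is congruent to its $t_i$ modulo both
$p$ and $Q$. By Lemma~\ref{lem:scan}(c), all marks in the ambient interval are
congruent to $a$ modulo $P$. By Lemma~\ref{lem:scan}(a) and translation by $P$, every
such time $t$ with $t-(a-e_0)\ge b$ is a mark. So the marks up to time $a$ form a
progression
\[
 a_0,\ a_0+P,\ \dots,\ a .
\]
The same holds on $x$, which agrees with $\tilde x$ on $[b,a)$.

\medskip
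\emph{The test.}
In the text $x$ the interval $[a,j]$ is $k$-short, since
$S_k\cap(a,j)\subseteq(a,j']$. Let $U$ and $U'$ be independent letter tests for
$[a,j]$ and $[a,j']$ in $x$. Let $\omega$ be the state of $U'$ after reading
$\tilde x[a,a+P)$ from time $a$.

The first mark is \emph{expected} if it comes at time $a_0$. A later mark is expected
if it comes $P$ steps after the previous mark and $U'$ is then in state $\omega$. At
each expected mark the machine makes a \emph{launch}: it restarts $U$ and $U'$, and
it stores the current time modulo $q$. From the first unexpected mark on, it ignores
all marks and lets $U$ run.

The machine compares times modulo $q$. Suppose first that it compares and stores them
exactly. Then on any text the launches form an initial segment of
$a_0,a_0+P,\dots$, and on $x$ they include $a$. With probability at least $1/2$, both
of the following hold for the runs of $U$ and $U'$ started at $a$.
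\begin{itemize}
\item At time $e$, the states of $U$ on $x$ and on $x'$ differ.
\item If $a+P\le e$, then at time $a+P$ the state of $U'$ on $x$ differs from its state
on $x'$ when $j<j_0$, and from $\omega$ when $j_0\le j$.
\end{itemize}
The second item uses $j'<a+P$, and in the case $j_0\le j$ it applies $(A_k)$ with
$\tilde x$ as the other text. Assume that both items hold, and consider the last
launch up to time $e$.

If the last launch on $x$ is at $a$, then either the last launch on $x'$ is not at $a$,
or the states of $U$ at time $e$ differ. If the last launch on $x$ is later than $a$,
then $U'$ was in state $\omega$ on $x$ at time $a+P$. This forces $j<j_0$, and on $x'$
there is then no launch after $a$. In every case the two runs end in different states.

Working modulo $q$ can change this conclusion only if $q$ divides one of at most three
nonzero integers. They are the error of the first mistimed mark on $x$, the same on
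$x'$, and the difference of the two last launch times. They are determined by the exact
process, so they do not depend on $q$, and their absolute values are at most $\Lambda$.
The success probability is therefore at least $1/2-3/400>0.49$.

The state consists of the counter, together with either a state of the navigator or two
stored residues, a flag, and states of the scanner, $U$ and $U'$. So the size is at most
\[
 M\bigl(M^6\sigma_k^7+2M^4\sigma_k^5\bigr)\le M^8\sigma_k^7 .
\]
The number of exceptional primes is at most $M^2(C_k+F)+MC_k+L\le C_{k+1}$. This proves
$(A_{k+1})$, and with it Proposition~\ref{prop:main} and Theorem~\ref{thm:main}. \qed

\section{Conclusion}\label{sec:concl}

We have shown that $\sep(n)=n^{o(1)}$. Almost all states of the automaton are spent on
a single counter modulo $Q$. The remaining control is small because the many tests
needed at each scale are performed in chronological order (Lemma~\ref{lem:chen}), and
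only a bounded number of smaller machines run side by side. That bounded number still
raises the size of the control to a fixed power at each scale. This is what limits us
to about $\log\log n$ scales.

\subsection{Open questions}

\begin{itemize}
\item The gap to the logarithmic lower bound remains large.
\begin{quote}\emph{Is $\sep(n)$ bounded by a power of $\log n$?}\end{quote}

\item If the size of the control grew only by a factor $\log^{O(1)}n$ per scale, many
more scales could be used.
\begin{quote}\emph{Can one reach
$\sep(n)\le\exp\bigl((\log n)^{1/2+o(1)}\bigr)$?}\end{quote}

\item Our machines discard attempts, so their transitions are not invertible. For
permutation automata, Robson \cite{Rob2} proved the bound $O(\sqrt n)$.
\begin{quote}\emph{Do permutation automata with $n^{o(1)}$ states suffice?}\end{quote}
\end{itemize}

\begin{thebibliography}{99}

\bibitem{BKSS} A.~A. Bulatov, O.~Karpova, A.~M. Shur and K.~Startsev.
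Lower bounds on words separation: are there short identities in transformation
semigroups? \emph{Electron. J. Combin.} 24(3), 2017.

\bibitem{Cha} Z.~Chase. Separating words and trace reconstruction.
\emph{Proc. 53rd ACM STOC}, 21--31, 2021.

\bibitem{DESW} E.~D. Demaine, S.~Eisenstat, J.~Shallit and D.~A. Wilson.
Remarks on separating words. \emph{Proc. DCFS}, LNCS 6808, 147--157, 2011.

\bibitem{DET} J.~Diehl, K.~Ebrahimi-Fard and N.~Tapia. Tropical time series,
iterated-sums signatures and quasisymmetric functions. arXiv:2009.08443.

\bibitem{FW} N.~J. Fine and H.~S. Wilf. Uniqueness theorems for periodic functions.
\emph{Proc. Amer. Math. Soc.} 16, 109--114, 1965.

\bibitem{GK} P.~Goral\v{c}\'ik and V.~Koubek. On discerning words by automata.
\emph{Proc. ICALP}, LNCS 226, 116--122, 1986.

\bibitem{IM} Z.~Izhakian and G.~Merlet. Semigroup identities of tropical matrices
through matrix ranks. arXiv:1806.11028.

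\bibitem{KK} D.~Kempa and T.~Kociumaka. String synchronizing sets: sublinear-time BWT
construction and optimal LCE data structure. \emph{Proc. 51st ACM STOC}, 2019.

\bibitem{KLRS} E.~Kushilevitz, N.~Linial, Y.~Rabinovich and M.~Saks. Witness sets for
families of binary vectors. \emph{J. Combin. Theory Ser. A} 73, 376--380, 1996.

\bibitem{Rob} J.~M. Robson. Separating strings with small automata.
\emph{Inform. Process. Lett.} 30, 209--214, 1989.

\bibitem{Rob2} J.~M. Robson. Separating words with machines and groups.
\emph{RAIRO Inform. Th\'eor. Appl.} 30, 81--86, 1996.

\bibitem{Vis} U.~Vishkin. Deterministic sampling: a new technique for fast pattern
matching. \emph{SIAM J. Comput.} 20, 22--40, 1991.

\end{thebibliography}
\end{document}
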